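\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\def\R{\mathbb{R}}
\def\ve{\varepsilon}
\def\dist{\operatorname{dist}}
\def\reg{\operatorname{reg}}
\def\pf{\noindent\textbf{Proof}\quad}
\def\qed{\hfill$\Box$\medskip}

\begin{document}

\begin{center}\Large\textbf{Uniqueness of Minimal Smoothings for Cones\\ with Non-Isolated Singularities}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

The singularities of an area minimizing hypersurface are modelled on area minimizing cones. When the hypersurface is pushed to one side, the new models are minimal hypersurfaces lying on one side of such a cone. To control the perturbation one needs to know all of these models.

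In this paper we classify them for every area minimizing cone in $\R^9$, the first dimension with non-isolated singularities, and for large classes of cones in all higher dimensions. The hypersurfaces we classify need not be smooth, stable or minimizing.

Let $C^n\subset\R^{n+1}$ be a singular area minimizing cone of density $\Theta_C$, and let $E_C$ be a component of its complement. A \textbf{minimal boundary} is the boundary of a locally perimeter minimizing set in $\R^{n+1}$. A \textbf{leaf} is a smooth minimal boundary $H\subset E_C$ which meets each ray in $E_C$ once and transversally. Its dilates foliate $E_C$, and $\phi(p)=\langle p,\nu(p)\rangle$ is a positive \textbf{Jacobi field} on $H$, that is, $\Delta\phi+|A|^2\phi=0$.

If $C$ is singular only at $0$, Hardt and Simon \cite{HS} proved that a leaf exists and that its dilates are the only minimal boundaries in $E_C$. Lohkamp \cite{Lo} stated this for all cones. Wang \cite[Th.~1.1]{W} proved that a leaf always exists. He describes the argument of \cite{Lo} as seemingly incomplete and lists uniqueness as open, even for cylinders. The general case is still recorded as unknown in \cite{N}. Beyond isolated singularities, the best result we know is that of Edelen and Sz\'ekelyhidi \cite{ES}, who extended work of Simon \cite{S4}. They obtain the conclusion below for $C_0\times\R^k$, where $C_0$ is singular only at $0$ and is both strictly stable and strictly minimizing.

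Here a cone $C_0^m$ is \emph{strictly stable} if $\int|\nabla f|^2-|A|^2f^2\ge\delta\int |x|^{-2}f^2$ for some $\delta>0$ and all $f$ compactly supported in its regular part. It is \emph{strictly minimizing} if, for some $\delta>0$ and all $R>1$, each integral current which avoids $B_1$ and has the same boundary as $C_0\cap B_R$ has mass at least $|C_0\cap B_R|+\delta$.

A \emph{blow-up} of $C$ at $z\in C\cap S^n$ is a limit of $(C-z_j)/r_j$ with $z_j\in C$, $z_j\to z$, $r_j\to0$. We call $C$ \textbf{strictly conical at $z$} if each non-flat blow-up at $z$ is congruent to one of finitely many products $C_0\times\R^k$, where $C_0$ is a strictly stable and strictly minimizing cone without translation symmetries. The cones $C_0$ may have non-isolated singularities.

\medskip
\noindent\textbf{Theorem (Unique Cone Smoothing)} {\itshape Let $C^n\subset\R^{n+1}$ be a singular area minimizing cone which satisfies \textbf{one} of the following conditions.
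\begin{itemize}
\item[(A)] \textbf{Low Dimensions}\quad $n+1\le9$.
\item[(B)] \textbf{Stratified Cones}\quad $C$ is strictly conical at each point of $C\cap S^n$. Nothing is assumed at the vertex.
\item[(C)] \textbf{Cylinders}\quad $C=C_0^m\times\R^k$ with $C_0$ singular only at $0$, and either $k\le2$, or $m=7$, or $C_0$ is strictly minimizing, or $C_0$ is not strictly stable.
\item[(D)] \textbf{Controlled Foliations}\quad For some leaf in $E_C$, all Jacobi fields induced by $\phi$ at infinity are locally square integrable, cf.\ Definition \ref{tame}.
\end{itemize}
Let $H_C\subset E_C$ be a leaf. Then every nonzero stationary integral $n$-varifold in $\R^{n+1}$ with support in $\overline{E_C}$ and density at infinity less than $2\Theta_C$ equals $C$ or $t\cdot H_C$ for some $t>0$, with multiplicity one.

In particular, every minimal boundary in $E_C$ is \textbf{smooth}, and it is \textbf{unique} up to scaling.}
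\medskip

We call this conclusion the \textbf{Liouville property}. The sum of two leaves shows that the bound $2\Theta_C$ is sharp. In cases (A)--(D) the theorem proves the uniqueness asserted in \cite{Lo} and extends it from minimizers to stationary varifolds. We do not prove uniqueness for every cone in dimensions $n+1\ge10$. There the theorem reduces it to the linear condition (D) on a single leaf. We neither address the minimal growth assertion of \cite{Lo} nor use any result of that paper.

\medskip
\noindent\textbf{Outline of the Proof}\quad As in \cite{ES}, the main step is to show that the distance between the varifold and a leaf cannot concentrate near the singular set. The barriers and expansions of \cite{ES} rely on the product structure. We use instead the first and the last point at which a ray meets the varifold. These define a supersolution and a subsolution of a divergence form equation on $H$ with weight $\phi^2$. Condition (D) makes this a Muckenhoupt weight, and a De Giorgi--Stampacchia argument gives non-concentration. The varifold is then trapped between two leaves, and the same estimate shows that these coincide. Finally we verify the weight condition. For (B) we use an induction over tangent cones and Hardy inequalities, two themes of \cite{Lo}. The cylinders in (C) for which the weight condition fails are treated by parabolicity.

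\medskip
\noindent\textbf{Applications}\quad In each of the four cases, an orthogonal map which preserves $E_C$ preserves every minimal boundary in $E_C$. For explicit examples with arbitrarily many singular strata, consider
\[D_l=\{Z\in\mathbb C^{l\times l}:\operatorname{Re}\det Z=0\},\qquad l\ge2.\]
Cui \cite{Cu} proved that these cones are strictly minimizing and strictly stable. They have no translation symmetries, since $D_2$ is the Simons cone and $SU(l)\times SU(l)$ acts irreducibly over $\R$ for $l\ge3$. To compute a blow-up, use the singular value decomposition to write $z_j=\operatorname{diag}(X_j,Y_j)$, up to unitary factors, with $r_jX_j^{-1}\to0$ and $Y_j/r_j\to Y\in\mathbb C^{i\times i}$, $i<l$. By the Schur complement formula,
\[r_j^{-i}(\det X_j)^{-1}\det(z_j+r_jZ)\to\det(Y+Z_{22}).\]
Thus the blow-up is congruent to $D_i\times\R^k$ if $i\ge2$, and flat if $i=1$. It is also flat if $i=0$, since at the scale of the smallest singular value $z_j$ converges to a regular point. So (B) applies: \emph{each side of each $D_l$ has a unique minimal smoothing.}

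\section{Asymptotics of Leaves and One-Sided Varifolds}

In this chapter we collect the estimates for $\phi$, and for the approach of a varifold to $C$, on which the comparison argument rests. We write $|\cdot|$ for $n$-dimensional area. The signs $\lesssim$ and $\approx$ hide positive constants independent of the points and scales involved.

\subsection{Minimal Boundaries}

For a minimal boundary $M$ and $p\in M$, let $\rho(p)=\rho_M(p)$ be the supremum of all $r$ such that $M\cap B_r(p)$ is smooth with $|A|\le1/r$. Unless $M$ is flat, $\rho$ is finite and $1$-Lipschitz. We use the following known facts.

\begin{itemize}
\item[(M1)] \emph{Compactness} \cite{S1,BG}. Minimal boundaries through $0$ subconverge to a minimal boundary $M$. The convergence holds as varifolds, locally in Hausdorff distance, and smoothly along $\reg M$, and $\rho$ converges. The singular set has dimension at most $n-7$, $\reg M$ is connected, and $|M\cap B_r(p)|\approx r^n$ for $p\in M$.
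\item[(M2)] \emph{Weak Harnack inequality} \cite{BG}, see also \cite[Cor.~3.5]{W}. A positive superharmonic function $u$ on $\reg M$ satisfies $\int_{B_r(p)}u\le c_nr^n\inf_{B_r(p)}u$ for all $p\in M$, $r>0$.
\item[(M3)] \emph{Maximum principles} \cite{SW,Wh,I}. The support of a stationary $n$-varifold cannot touch a smooth hypersurface from the side into which its mean curvature vector strictly points. If it touches a connected smooth minimal hypersurface from one side, it contains it. If the supports of two stationary integral $n$-varifolds meet, the intersection has positive $\mathcal H^{n-2}$-measure.
\end{itemize}

Suppose a stationary integral varifold $V'$ lies in the closure of one side of $M$ and meets $M$. By (M3) it meets $\reg M$, and hence contains $M$. Therefore
\begin{equation}\label{touch}V'-M\ \text{ is again a stationary integral varifold, possibly zero.}\end{equation}
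Positive Jacobi fields $u$ are superharmonic. So (M2) and the classical Harnack inequality give
\begin{equation}\label{point}u(y)\le c(n,\sigma)\inf\nolimits_{B_r(p)}u\qquad\text{if }y\in B_r(p),\ \rho(y)\ge\sigma r.\end{equation}
In particular, along a convergent sequence in (M1), positive Jacobi fields with $\inf_{B_1}u_j=1$ subconverge smoothly to a positive Jacobi field on $\reg M$.

\subsection{Tame Leaves}

We normalize leaves by $\dist(0,H)=1$ and put $s=\log|p|\ge0$ on $H$.

\begin{definition}\label{tame} Let $z\in C\cap S^n$. Take $p_j\in H$ and $r_j>0$ with $|p_j|\to\infty$, $p_j/|p_j|\to z$ and $r_j/|p_j|\to0$. A subsequential limit $M$ of $(H-p_j)/r_j$ is a \textbf{limit of $H$ at $z$}. A corresponding limit $u$ of $\phi/\inf_{B_{r_j}(p_j)}\phi$ is an \textbf{induced Jacobi field}. Condition (D) means that $u\in L^2(M\cap B_R)$ for all such $z,M,u$ and all $R$.

A ball $B_r(p)$, $p\in H$, is \textbf{$K$-remote} if $|p|\ge K$ and $r\le|p|/K$. It is $K$-remote at $z$ if also $\big|p/|p|-z\big|\le1/K$. The leaf is \textbf{tame} (at $z$) if there are $q>2$ and $K\ge1$ such that
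\begin{equation}\label{rh}\int_{H\cap B_r(p)}\phi^q\le Kr^n\phi(p)^q\end{equation}
for all balls which are $K$-remote (at $z$).
\end{definition}

By compactness of $C\cap S^n$ and H\"older's inequality, a leaf which is tame at each $z$ is tame.

\begin{proposition}\label{self} If all Jacobi fields induced at $z$ are locally square integrable, then $H$ is tame at $z$.\end{proposition}

\pf For $B=B_r(p)$ put $I_q(B)=r^n(\inf_B\phi)^q$. We claim that there are $q>2$ and $K$ with the following property. For each ball $B$ which is $K$-remote at $z$, there are finitely many balls $B_i$ with centers in $H\cap B_{2r}(p)$ and radii at most $r/4$ such that
\begin{equation}\label{cover}\phi\le K\inf\nolimits_B\phi\ \text{ on }B\setminus\textstyle\bigcup B_i,\qquad\sum I_q(B_i)\le\frac12I_q(B).\end{equation}
Otherwise take counterexamples for $q=2+1/j$, $K=j$, and pass to a limit $(M,u)$. Cover the singular set of $M$ in $\overline{B_1}$ by balls $B_\delta(x_i)$ centered on it, with the $B_{\delta/2}(x_i)$ disjoint. The sum $\sum\delta^n(\inf_{B_{\delta/2}(x_i)}u)^2$ is at most a constant times the integral of $u^2$ over these disjoint balls, so it tends to $0$ with $\delta$. Fix a small $\delta$, and take balls of radius $2\delta$ about nearby points of the rescaled leaves. Outside them the convergence is smooth. Hence \eqref{cover} holds for large $j$, a contradiction.

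Now start with a ball $B$ which is $20K$-remote at $z$, and iterate \eqref{cover}. All descendants have centers in $B_{3r}(p)$ and are $K$-remote at $z$. The sum of $I_q$ over the $i$-th generation is at most $2^{-i}I_q(B)$. Since $\phi$ is continuous and positive, the integral of $\phi^q$ over this generation tends to $0$. Summing over the uncovered parts gives $\int_B\phi^q\lesssim\sum_i2^{-i}I_q(B)$. \qed

Tameness yields a weighted Sobolev inequality. The argument is the usual one for Muckenhoupt weights. The same kernel is used in \cite{N} with the weight $\phi$.

\begin{lemma}\label{fk} Let $H$ be tame and $R=e^{s_0}$ large. On $P=\{p\in H:|s-s_0|\le1\}$ put $d\mu=(R^n\min_P\phi^2)^{-1}\phi^2\,d\mathcal H^n$. Then $\mu(Z)\lesssim(|Z|/R^n)^{1-2/q}$ for $Z\subset P$. For Lipschitz functions $\chi\ge0$ supported in $P$,
\[\int\chi\,d\mu\lesssim R\,\mu(\{\chi>0\})^{1/n}\int|\nabla\chi|\,d\mu.\]
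\end{lemma}

\pf By (M2), $\int_{H\cap B_{4R}}\phi\lesssim R^n\min_P\phi$. So each ball of radius $R/10K$ centered on $P$ contains a point with $\phi\lesssim\min_P\phi$. Apply \eqref{rh} at these points with radius $R/5K$. This gives $\int_P\phi^q\lesssim R^n\min_P\phi^q$, and the first claim follows. Together with \eqref{rh} it also gives $\int_{P\cap B_r(y)}\phi^2\lesssim r^n\phi(y)^2$ for all $y\in P$ and all $r>0$.

Let $Z=\{\chi>0\}$ and $r=R\mu(Z)^{1/n}$. Summing over dyadic annuli inside $B_r(y)$, we obtain
\[\int_Z|x-y|^{1-n}\phi(x)^2dx\lesssim\big(r+r^{1-n}R^n\mu(Z)\big)\phi(y)^2=2r\phi(y)^2.\]
Since $H$ is minimal, the tangential divergence of $y\mapsto(y-x)/|y-x|^n$ is nonnegative. Hence $n\omega_n\chi(x)\le\int_H|\nabla\chi(y)||x-y|^{1-n}dy$. Multiply by $\phi(x)^2$ and integrate over $Z$. \qed

\subsection{Convergence towards the Cone}

This section applies to every minimizing cone. Let $V$ be a varifold as in the Theorem. By repeated use of \eqref{touch}, a nonzero stationary integral cone in $\overline{E_C}$ is an integer multiple of $C$. So the tangent cone of $V$ at infinity is $C$, with multiplicity one. If the support of $V$ meets $C$, then $V-C$ has density zero at infinity, and $V=C$. Note also that each minimal boundary in $\overline{E_C}$ satisfies the density hypothesis, since its tangent cones at infinity have multiplicity one.

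\emph{Until the end of Chapter 3 we assume that the support $T$ of $V$ lies in $E_C$.} For $z\in C$ put $t(z)=\dist(z,T)>0$. The use of Jacobi fields below follows \cite{S3,I,CMS}.

\begin{lemma}\label{mult} Let $z_j\in C$, $r_j/t(z_j)\to\infty$ and $(C-z_j)/r_j\to M$. Then $(V-z_j)/r_j\to M$ with multiplicity one.\end{lemma}

\pf By monotonicity, Allard's compactness theorem and \eqref{touch}, any subsequential limit has the form $M+V'$. Fix a continuous compactly supported $\eta\ge1_{[0,1]}$ and put
\[D_j(r)=r^{-n}\int\eta(|x-z_j|/r)\,d(\|V\|-\|C\|).\]
For fixed $j$ this tends to $0$ as $r\to\infty$. If $V'\ne0$, its density at infinity is at least $1$. Then for large $j$ there is a largest $r_j'\ge r_j$ with $D_j(r'_j)=\omega_n/2$. At the scales $r_j'$ we get a limit $M''+V''$ for which $r^{-n}\int\eta(|x|/r)\,d\|V''\|$ equals $\omega_n/2$ at $r=1$ and is at most $\omega_n/2$ for $r\ge1$. So $V''$ is nonzero with density at infinity at most $1/2$, which is impossible. \qed

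By Allard's regularity theorem, near compact subsets of $\reg M$ the rescaled $T$ is a single smooth graph over the rescaled cone. The height is positive and solves a linear elliptic equation which converges to the Jacobi equation. So \emph{the heights, normalized at one point, subconverge smoothly to a positive Jacobi field on $\reg M$.}

\begin{lemma}\label{poly} There is $N\ge1$ with $|x|^{-N}\lesssim\dist(x/|x|,C)\lesssim|x|^{-1/N}$ for all $x\in T$.\end{lemma}

\pf By (M1) there is $\sigma(n)>0$ such that each ball $B_r(z)$, $z\in C$, contains a point of $C$ with $\rho_C\ge\sigma r$. Put
\[U(z,r)=\max\{\dist(y,T):y\in C\cap\overline{B_r(z)},\ \rho_C(y)\ge\sigma r\}.\]
Choose $\theta\in(0,1)$ with $\theta^{1/2}c(n,\sigma/2)<1$, where $c$ is the constant in \eqref{point}. There is $L\ge1$ such that
\[\theta^{1/2}\le U(z,\theta r)/U(z,r)\le\theta^{-L}\qquad\text{whenever }r\ge Lt(z).\]
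Indeed, along counterexamples with $L\to\infty$, the quotient subconverges to $u(y')/u(y)$. Here $u$ is a positive Jacobi field, $y,y'\in\reg M\cap\overline{B_1}$ and $\rho(y)\ge\sigma$. This limit is finite, and it exceeds $\theta^{1/2}$ by \eqref{point} on $B_2$.

Next, $U(z,Lt(z))\approx t(z)$. The upper bound is the triangle inequality. If the lower bound failed, a limit of $V$ at the scales $t(z)$ would touch the limit $M\ni0$ of $C$ and have distance $1$ from $0$. This contradicts \eqref{touch}. By iteration,
\[(t(z)/R)^{L+1}\lesssim U(z,R)/R\lesssim(t(z)/R)^{1/2}\qquad\text{for }R=\theta^{-i}Lt(z),\ i\ge0.\]
For large $|z|$ we have $t(z)=o(|z|)$. Choose such a radius $R$ for $z$ and such a radius $R'$ for the vertex, both in $[|z|,|z|/\theta]$. Convergence of the normalized heights gives $U(z,R)\approx U(0,R')$. Hence $|z|^{-N}\lesssim t(z)/|z|\lesssim|z|^{-1/N}$ with $N=2L+2$.

Finally let $z\in C$ be nearest to $x\in T$. Then $t(z)\le|x-z|\lesssim t(z)$. The second inequality holds because otherwise Lemma \ref{mult}, at the scales $|x-z|$, would give a point of $M$ at distance $1$ from $M$. This proves the claim for large $|x|$. The rest of $T$ is a compact subset of $E_C$. \qed

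Near a compact set $\Gamma\subset\reg C\cap S^n$ we use the coordinates $e^\tau(\cos\vartheta\cdot\xi+\sin\vartheta\cdot\nu_C(\xi))$, with $\xi\in\Gamma$ and $|\vartheta|$ small. For large $\tau$, $T$ is a graph $\vartheta=g_T(\xi,\tau)>0$. For bounded $\tau$, $\vartheta$ is bounded away from $0$ on $T$. Fix a regular point $\xi_0\in\Gamma$. If $\tau_j\to\infty$, then $g_T(\xi,\tau_j+t)/g_T(\xi_0,\tau_j)$ subconverges to $e^{-t}u(e^t\xi)$ for a positive Jacobi field $u$ on $\reg C$. By \eqref{point}, $u(e^t\xi_0)\lesssim u(\xi_0)$ for $t\ge0$, uniformly in $u$. We use this for one large $t$ and iterate. For large $\tau$ we get
\begin{equation}\label{wedge}
\begin{aligned}
g_T(\xi,\tau')&\approx g_T(\xi_0,\tau)&&\text{for }\xi\in\Gamma,\ |\tau'-\tau|\le1,\\
g_T(\xi_0,\tau+t)&\lesssim e^{-t/2}g_T(\xi_0,\tau)&&\text{for }t\ge0.
\end{aligned}
\end{equation}
All of this also applies to a leaf $H$ in place of $T$. Since $H$ is a radial graph, $g_H$ is strictly decreasing in $\tau$.

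\section{Radial Graphs in $E_C$}

We now compare $T$ with the dilates of a leaf $H$ and derive two criteria for the Liouville property.

\subsection{Radial Envelopes}

For a function $w$ on $H$, the hypersurface $\{e^{w(p)}p\}$ has area element $e^{nw}W$, where
\[a=1+\langle p,\nabla w\rangle,\qquad W=\sqrt{a^2+\phi^2|\nabla w|^2}.\]
Since $\operatorname{div}_Hp^\top=n$, the term $e^{nw}a=\frac1n\operatorname{div}_H(e^{nw}p^\top)$ is a null Lagrangian. Put
\[f=W-a\ge0,\qquad h=f/W,\qquad F=\frac{\partial f}{\partial(\nabla w)}=\frac{\phi^2\nabla w}{W}-h\,p^\top.\]
We have $\phi^2|\nabla w|^2=f(W+a)\le2fW$ and $W\le1+|p||\nabla w|$. Therefore
\begin{equation}\label{alg}\langle F,\nabla w\rangle=f+h,\qquad\frac{\phi^2|\nabla w|}W\le\phi\sqrt{2h},\qquad\phi^2|\nabla w|\le2\phi\sqrt f+4|p|f.\end{equation}
The first variation of area in the direction $e^{-nw}\chi$ is thus $\int\langle F,\nabla\chi\rangle-nh\chi$. We call a Lipschitz function $w$ a \emph{subsolution} (upper sign) or a \emph{supersolution} (lower sign) if
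\begin{equation}\label{weak}\pm\int_H\big(\langle F,\nabla\chi\rangle-nh\chi\big)\le0\end{equation}
for all compactly supported Lipschitz $\chi\ge0$. For $\tilde v=\pm w-\psi(s)$ and $\beta=|p^\top|^2/|p|^2\in[0,1]$, \eqref{alg} gives
\begin{equation}\label{tilt}\pm\langle F,\nabla\tilde v\rangle\ge f+(1\pm\beta\psi')h-|\psi'|\,\phi\sqrt{2h}/|p|.\end{equation}

The \textbf{radial envelopes} of $T$ are
\[w^+(p)=\sup\{t:e^tp\in T\},\qquad w^-(p)=\inf\{t:e^tp\in T\}.\]
The functions $\pm w^\pm$ are upper semicontinuous, with value $-\infty$ on rays which miss $T$. Apply Lemma \ref{poly} to $T$ and to $H$, with a common $N$. This gives
\begin{equation}\label{apr}w^+\le N^2s+O(1),\qquad-w^-\le(1-N^{-2})s+O(1).\end{equation}
In view of \eqref{tilt}, it matters that the second slope is less than $1$.

For large $s_0$ let $S_\pm(s_0)$ be the maximum of $\pm w^\pm$ on $\{s\le s_0\}$. \emph{This maximum is attained on $\{s=s_0\}$.} Indeed, at an interior maximum $T$ touches a dilate of $H\cap\{s<s_0\}$ from one side. By (M3) it contains a component of that dilate, and every component reaches the boundary.

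The next lemma is Jensen's sup-convolution, adapted to the sphere.

\begin{lemma}\label{conv} Let $b\in\R$. On each relatively compact open subset of $H$, $\max(\pm w^\pm,b)$ is the decreasing limit, as $\ve\to0$, of Lipschitz functions $\pm w_\ve$ such that $w_\ve$ satisfies \eqref{weak}.\end{lemma}

\pf We treat the upper sign; the other is symmetric. The function $\max(w^+,b)$ is the upper envelope of $T\cup e^bH$. Regard $\tau=s+\max(w^+,b)$ as a locally bounded function on $E_C\cap S^n$. Put
\[\tau_\ve(\omega)=\max_{\omega'}\big(\tau(\omega')-|\omega-\omega'|^2/\ve\big),\]
where $\omega'$ ranges over a compact neighborhood of the closure of the given set. Then $\tau_\ve$ is semiconvex and decreases to $\tau$. For small $\ve$ the maximizers are interior.

Let $\omega_0'$ be a maximizer for $\omega_0$, and let $O$ be the rotation in their common plane with $O\omega_0=\omega_0'$. Since $|O\omega-\omega|\le|\omega_0'-\omega_0|$, we have $\tau_\ve\ge\tau\circ O-|\omega_0-\omega_0'|^2/\ve$ near $\omega_0$, with equality at $\omega_0$. So a rotated and dilated copy of $T\cup e^bH$ touches the radial graph of $e^{\tau_\ve}$ from inside. By (M3), $w_\ve=\tau_\ve-s$ satisfies $\operatorname{div}F+nh\ge0$ wherever it is twice differentiable, hence almost everywhere.

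Now mollify in charts. The Hessians stay bounded below and converge almost everywhere. By ellipticity, Fatou's lemma applies and gives \eqref{weak}. \qed

As in Dini's theorem, a strict continuous upper bound for $\max(\pm w^\pm,b)$ on a compact set also holds for $\pm w_\ve$ when $\ve$ is small.

\subsection{Non-Concentration}

\begin{proposition}\label{nc} Let $H$ be tame. Fix a sign and $\kappa\ge0$, with $\kappa<1$ for the lower sign. There are $c_0,K_0,\alpha>0$ with the following property. Let $R=e^{s_0}$ be large, $P=\{|s-s_0|\le1\}$, $G\subset P$ compact, $b\in\R$ and $0<c\le c_0$. Suppose that $v=\pm w^\pm-b$ satisfies
\[v\le\kappa(s-s_0)_+\ \text{ on }P,\qquad v\le-c\ \text{ on }G.\]
Then $v\le-c+K_0(\kappa+c)\big(|P\setminus G|/R^n\big)^\alpha$ on $\{s=s_0\}$.
\end{proposition}

\pf Put $\psi=\kappa(s-s_0)_++4c|s-s_0|$ and $\Lambda=\kappa+c$, and fix $k_0\in(-c,0)$. Approximate $\max(v,-2c)$ by $v_\ve=\pm w_\ve-b$ as in Lemma \ref{conv}, and let $\tilde v=v_\ve-\psi$. For small $\ve$ we have $\tilde v<c$ on $P$. We also have $\tilde v<k_0$ on $G$ and where $|s-s_0|\ge1/2$.

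For $k\ge k_0$ test \eqref{weak} with $\chi=(\tilde v-k)_+\le2c$, and let $Z_k=\{\chi>0\}$. By \eqref{tilt}, the resulting coefficient of $h$ is at least $1-4c-2nc$ for the upper sign and at least $1-\kappa-4c$ for the lower sign. For small $c_0$ it has a positive lower bound. Young's inequality gives
\[\int_{Z_k}f\lesssim\Lambda^2R^{-2}\int_{Z_k}\phi^2.\]
The last inequality in \eqref{alg} now yields $\int|\nabla\chi|\,d\mu\lesssim\Lambda R^{-1}\mu(Z_k)$. By Lemma \ref{fk}, $Y(k)=\int(\tilde v-k)_+d\mu$ satisfies
\[Y(k)\lesssim\Lambda\mu(Z_k)^{1+1/n},\qquad Y'(k)=-\mu(Z_k)\ \text{ a.e.}\]
So $Y^{1/(n+1)}$ decreases at a rate $\gtrsim\Lambda^{-n/(n+1)}$ as long as it is positive. Hence $\max\tilde v-k_0\lesssim\Lambda\mu(Z_{k_0})^{1/n}$. Since $Z_{k_0}\subset P\setminus G$, the claim follows with $\alpha=(1-2/q)/n$ when $k_0\to-c$. \qed

\subsection{Liouville Theorems}

\begin{proposition}\label{liou} If $E_C$ contains a tame leaf $H$, it has the Liouville property.\end{proposition}

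\pf For $s_j\to\infty$ and $\Gamma$ as in \eqref{wedge}, let $P_j=\{|s-s_j|\le1\}$. Let $G_j\subset P_j$ be the graph of $g_H$ over $\Gamma\times[s_j-1,s_j+1]$. Since $e^{-s_j}H\to C$, we can make $\limsup e^{-ns_j}|P_j\setminus G_j|$ as small as we like by enlarging $\Gamma$.

\emph{Step 1: $T$ lies between two leaves.} Choose $\delta>0$ and $\kappa$ with $1-N^{-2}+\delta N^2<\kappa<1$. By \eqref{apr}, the upper semicontinuous function $S_-(s)+\delta S_+(s)-\kappa s$ tends to $-\infty$. Let $s_j$ maximize it on $[j,\infty)$. Both $S_\pm$ are nondecreasing, so for all large $s$
\[S_-(s)\le S_-(s_j)+\kappa(s-s_j)_+,\qquad S_+(s)\le S_+(s_j)+\delta^{-1}\kappa(s-s_j)_+.\]
Thus $v=\pm w^\pm-S_\pm(s_j)$ satisfies the first hypothesis of Proposition \ref{nc}, and it vanishes somewhere on $\{s=s_j\}$. Take $c=c_0$, and fix $\Gamma$ so large that the conclusion of that proposition would give $v<0$ there. Then the second hypothesis must fail. So for large $j$
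\[S_+(s_j)+S_-(s_j)\le\sup\nolimits_{G_j}w^+-\inf\nolimits_{G_j}w^-+2c_0.\]
Suppose a point of $T$ of radius $e^\tau$ lies on a ray through $G_j$. Then $\tau$ is large, and \eqref{wedge} gives $g_T(\xi_0,\tau)\approx g_H(\xi_0,s_j)$. By the decay in \eqref{wedge}, any two such $\tau$ differ by a bounded amount. So the right side above is bounded in $j$, and $S_\pm$ are bounded.

\emph{Step 2: the two leaves coincide.} Let $b_+=\sup w^+$ and $b_-=\inf w^-$, and assume $b_-<b_+$. Fix $\Gamma$ so large that Proposition \ref{nc}, with $\kappa=0$ and either sign, gives $v\le-c/2$ for large $j$. This choice does not depend on $c$. We have
\[g_H(\xi,\tau-b_-)\le g_T(\xi,\tau)\le g_H(\xi,\tau-b_+).\]
Put $\tau=s_j+t$, divide by $g_H(\xi_0,s_j)$ and pass to subsequential limits $\hat g_H,\hat g_T$. Then
\[e^t\big(\hat g_H(\xi,t-b_+)-\hat g_T(\xi,t)\big)\quad\text{and}\quad e^t\big(\hat g_T(\xi,t)-\hat g_H(\xi,t-b_-)\big)\]
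are nonnegative Jacobi fields on $\reg C$. They do not both vanish, because $\hat g_H(\xi_0,t)$ is positive and tends to $0$ as $t\to\infty$. Since $\reg C$ is connected, one of them is positive everywhere.

Suppose it is the first. For some $c\in(0,c_0]$ we then have $\hat g_T(\xi,t)<\hat g_H(\xi,t-b_++c)$ on $\Gamma\times[b_--1,b_++1]$. Since $g_H$ is decreasing, this means $w^+\le b_+-c$ on $G_j$ for large $j$. Proposition \ref{nc} gives $S_+(s_j)\le b_+-c/2$, which contradicts $S_+(s_j)\to b_+$. If the second field is positive, the same argument applies to $b_--w^-$.

So $T\subset e^{b_+}H$. The constancy theorem and the density bound give $V=e^{b_+}H$. \qed

Very fast decay of $\phi$ can destroy tameness. In that situation we use a parabolicity argument.

\begin{proposition}\label{para} If a leaf satisfies $\int_{H\cap B_R}\phi^2\lesssim R^2\log R$ for large $R$, then $E_C$ has the Liouville property.\end{proposition}

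\pf The rays through the graph of $g_T$ fill an open set. So we can choose $b$ such that $v=\max(b-w^-,0)$ is positive on a set of positive measure. Fix $\kappa\in(1-N^{-2},1)$ and a large $L$. Let $\zeta$ vanish on $(-\infty,-L^2]$, equal $1$ on $[-L,\infty)$, and satisfy $\zeta'(t)=1/(|t|\log L)$ in between.

Take the approximations $v_\ve$ of Lemma \ref{conv} on a sufficiently large compact set, and put $\tilde v=v_\ve-\kappa s$. By \eqref{apr}, $-\tilde v\approx s$ for large $s$ and small $\ve$. Hence $\chi=(2-e^{-v_\ve})\zeta(\tilde v)^2$ is admissible in \eqref{weak}. From \eqref{alg} and \eqref{tilt},
\[\int\zeta^2\big(e^{-v_\ve}f+nh\big)\le4\int\zeta\zeta'\,\phi\sqrt{2h}/|p|.\]
By assumption the integral of $\phi^2/|p|^2$ over $\{i\le s\le i+1\}$ is $\lesssim i$. So Young's inequality gives
\[\int\zeta^2e^{-v_\ve}f\lesssim\int\zeta'(\tilde v)^2\phi^2/|p|^2\lesssim1/\log L.\]
As $L$ is arbitrary, \eqref{alg} shows that $\nabla v_\ve\to0$ in $L^1_{loc}$. Thus $w^-$ equals a finite constant $b'$ almost everywhere, and $T\supset e^{b'}H$. The stationary integral varifold $V-e^{b'}H$ has density zero at infinity, so it vanishes. \qed

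\section{Tameness of Leaves}

Propositions \ref{self} and \ref{liou} prove the Theorem in case (D). We now treat cases (C), (B) and (A), in this order.

\subsection{Cylindrical Cones}\label{cyl}

We begin with a version, for arbitrary singular sets, of one implication in \cite[Th.~3.2]{HS}.

\begin{lemma}\label{slow} Each leaf of a strictly minimizing cone satisfies $\int_H\phi^2/|p|^2=\infty$.\end{lemma}

\pf Put $\tau(s)=s$ for $s\le s_0$ and $\tau(s)=s_0+1-e^{s_0-s}$ for $s\ge s_0$. Let $w=\tau(s)-s$ and $R=e^{s_0+1}$. On $\{s>s_0\}$ we have $a\ge\tau'=e^{s_0-s}$ and $|\nabla w|\le1/|p|$. Hence
\[e^{nw}f\le e^{nw}\phi^2|\nabla w|^2/2a\le e^n\phi^2/|p|^2.\]
Elsewhere $f=0$. By the divergence theorem, $\int_{H\cap B_L}e^{nw}a=e^{n\tau(\log L)}L^{-n}|H\cap B_L|$, which tends to $|C\cap B_R|$ as $L\to\infty$. So the radial graph of $w$ has area at most $|C\cap B_R|+e^n\int_{s>s_0}\phi^2/|p|^2$.

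Suppose the integral is finite. The graph avoids $B_1$. Since $H/L\to C$, it has the same boundary as $C\cap B_R$, as a current. For large $s_0$ this contradicts strict minimality. \qed

Let $C_0^m$ be singular only at $0$, and let $\lambda_1$ be the first eigenvalue of $-\Delta-|A|^2$ on its link. Define $0<\gamma_1\le\gamma_2$ by $\gamma_1+\gamma_2=m-2$ and $\gamma_1\gamma_2=-\lambda_1$. Strict stability means $\gamma_1<\gamma_2$. Simons \cite{Ss} showed $\lambda_1\le-(m-1)$, and equality holds only for quadratic cones \cite{P}. In particular,
\begin{equation}\label{seven}\text{if }m=7,\text{ then }\gamma_2\le3,\text{ with equality only if $C_0$ is quadratic.}\end{equation}

The asymptotics in \cite[(1.9)]{HS} and Schauder estimates show that a leaf $H_0$ of $C_0$ has $\phi_0\approx|x|^{-\gamma}$ with $\gamma\in\{\gamma_1,\gamma_2\}$. When $\gamma_1=\gamma_2$ there may be an extra factor $\log(2|x|)$. The product $H_0\times\R^k$ is a leaf of $C_0\times\R^k$, with $\phi(x,y)=\phi_0(x)$.

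If $\gamma<m/2$, choose $q>2$ with $q\gamma<m$. Then \eqref{rh} is clear for $r\le|x|/2$, and follows by summing over dyadic annuli for $r\ge|x|/2$. So the leaf is tame for all $k$. This applies if $m=7$, by \eqref{seven}. It applies if $C_0$ is strictly minimizing, since Lemma \ref{slow} gives $\gamma\le(m-2)/2$. It also applies if $\gamma_1=\gamma_2$.

If $\gamma\ge m/2$, then $\int_{B_R}\phi^2\lesssim R^k\log R$, and Proposition \ref{para} applies for $k\le2$. This proves the Theorem in case (C). \qed

\subsection{Induction over the Strata}

Let $Q(u)=\int|\nabla u|^2-|A|^2u^2$. A minimal boundary $M$ is \textbf{$\ve$-Hardy} if $Q(u)\ge\ve\int\rho^{-2}u^2$ for all Lipschitz $u$ compactly supported in $\reg M$. It is \textbf{Hardy} if this holds for some $\ve>0$. This is the analogue of the positivity of the principal eigenvalue in \cite{Lo}. Being $\ve$-Hardy is preserved by similarities, by products with $\R^k$ and by limits. So it passes from a leaf to its cone. On a leaf we have the identity
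\begin{equation}\label{gs}Q(\eta\phi)=\int\phi^2|\nabla\eta|^2.\end{equation}

\begin{lemma}\label{ht} Suppose that $\rho(p)\ge2r$, or that the $\ve$-Hardy inequality holds for functions supported in $H\cap B_{2r}(p)$. Then \eqref{rh} holds with $q=2n/(n-2)$ and $K=K(n,\ve)$. In particular, Hardy leaves are tame.\end{lemma}

\pf In the first case use \eqref{point}. In the second, $|A|\le1/\rho$ gives $\int|\nabla u|^2\le(1+1/\ve)Q(u)$. Let $\eta$ be a cutoff between $B_r(p)$ and $B_{2r}(p)$, and let $l=(n+2)/2$. The Sobolev inequality of \cite{MS}, \eqref{gs} and H\"older's inequality give
\[\|\eta^l\phi\|_q\lesssim r^{-1}\|\eta^{l-1}\phi\|_2\le r^{-1}\|\eta^l\phi\|_q^{1-1/l}\,\|\phi\|_{L^1(B_{2r}(p))}^{1/l}.\]
By (M2), $\|\eta^l\phi\|_q\lesssim r^{n-l}\phi(p)=r^{n/q}\phi(p)$. \qed

\begin{lemma}\label{ims} Let $X_j\subset H$ be such that, for all choices of $p_j\in X_j$, all subsequential limits of $(H-p_j)/\rho(p_j)$ are $\ve$-Hardy. Then for large $j$ the $\ve/4$-Hardy inequality holds for functions supported in $X_j$.\end{lemma}

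\pf We use the IMS localization formula: if $\sum\chi_\iota^2=1$, then
\begin{equation}\label{loc}Q(u)=\sum Q(\chi_\iota u)-\int u^2\sum|\nabla\chi_\iota|^2.\end{equation}
Choose $\zeta\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb Z}\zeta(t-i)^2=1$. For $i\in\mathbb Z$ and $b\in\mathbb Z^{n+1}$ put
\[\chi_{i,b}(x)=\zeta\big(D^{-1}\log\rho(x)-i\big)\prod_{l=1}^{n+1}\zeta\big(e^{-D(i+2)}x_l-b_l\big).\]
Then $\sum|\nabla\chi_{i,b}|^2\le c_nD^{-2}\rho^{-2}$. Fix $D$ so large that this is at most $\frac\ve4\rho^{-2}$. If $p$ lies in the support of $\chi_{i,b}$, this support lies in $\{x:|x-p|\le L\rho(p),\ \rho(x)\ge\rho(p)/L\}$, where $L=L(n,D)$. Near these sets the convergence of $(H-p_j)/\rho(p_j)$ is smooth. So for large $j$ and all $p\in X_j$ they carry the $\ve/2$-Hardy inequality. Now apply \eqref{loc}. \qed

\begin{lemma}\label{lim} Suppose each non-flat blow-up of $C$ at $z$ is a translate of a cone with the Liouville property on both sides. Then each non-flat limit of $H$ at $z$ is a translate of one of these cones or of one of their leaves.\end{lemma}

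\pf Let $d_j=\dist(p_j,C)=o(|p_j|)$. If $d_j/r_j$ is bounded, the limit lies on one side of a translated blow-up. We apply the Liouville property, or the fact that a minimal boundary in a half-space is flat. If $d_j/r_j\to\infty$, the first case shows that the limit at the scales $d_j$ is smooth. So the limit at the scales $r_j$ is flat. \qed

\begin{proposition}\label{ind} Let $C$ be strictly stable and strictly minimizing. Suppose its non-flat blow-ups along $C\cap S^n$ are congruent to finitely many cones with Hardy leaves on both sides. Then each leaf $H$ of $C$ is Hardy.\end{proposition}

\pf By Lemma \ref{ht}, Proposition \ref{liou} and Lemma \ref{lim}, all limits of $H$ are $\ve$-Hardy for one $\ve>0$. So Lemma \ref{ims} applies to $X_j=\{|p|\ge j,\ \rho\le|p|/j\}$. Fix a large $j$. Choose $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $X_j$, $\chi_1=1$ on $X_{2j}$ and $|\nabla\chi_i|\lesssim1/|p|$. Outside $X_{2j}$ we have $\rho\gtrsim|p|$. Since $Q\ge0$, \eqref{loc} gives
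\[\int\rho^{-2}u^2\lesssim Q(u)+\int|p|^{-2}u^2.\]
This inequality is scale invariant and passes to $C$. By strict stability, $C$ is Hardy.

Since $\rho\lesssim|p|$ on $H$, Lemma \ref{ims} now applies to $X_j=\{|p|\ge j\}$ as well. The only new limits are translates of $C$. By \eqref{loc} there is a compact set $Z\subset H$ with
\[\int\rho^{-2}u^2\lesssim Q(u)+\int_Zu^2.\]
If $H$ is not Hardy, there are $u_j$ with $\int\rho^{-2}u_j^2=1$ and $Q(u_j)\to0$. By \eqref{gs} they subconverge in $L^2_{loc}$ to a multiple of $\phi$. The last inequality shows that this multiple is nonzero. Fatou's lemma gives $\int\phi^2/|p|^2\lesssim\int\phi^2/\rho^2<\infty$, contradicting Lemma \ref{slow}. \qed

\begin{proposition}\label{strict} If $C$ is strictly conical at $z$, then each leaf is tame at $z$.\end{proposition}

\pf Let $C_0$ be one of the finitely many factors which occur at $z$, and let $M$ be a non-flat blow-up of $C_0$ at a point of its link. By a diagonal argument, $M\times\R^k$ is congruent to a blow-up of $C$ at $z$. Also, $M$ is invariant in the former radial direction. Hence $M$ is congruent to $C_1\times\R^l$, where $C_1$ is a factor from the same list and $\dim C_1<\dim C_0$.

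By induction on the dimension, Proposition \ref{ind} shows that all factors have Hardy leaves on both sides. The induction starts with the factors which have only flat blow-ups along their links. As in the last proof, the limits of $H$ at $z$ are then uniformly Hardy. So Lemma \ref{ims} applies to
\[X_j=\{p\in H:\ |p|\ge j,\ \big|p/|p|-z\big|\le1/j,\ \rho(p)\le|p|/j\}.\]
Fix a large $j$, and let $B_r(p)$ be $20j$-remote at $z$. Either $\rho(p)\ge2r$, or $H\cap B_{2r}(p)\subset X_j$. Lemma \ref{ht} covers both cases. \qed

With Proposition \ref{liou}, this proves the Theorem in case (B).

\subsection{Cones in $\R^9$}

For $n=7$ the link is smooth and (B) applies. Let $n=8$. We show that each leaf is tame at each $z\in C\cap S^8$. At regular points this follows from Proposition \ref{strict}.

At a singular point $z$, a tangent cone has the form $C_0\times\R z$, where $C_0^7$ is singular only at $0$. By Simon's theorem \cite{S2}, applied to the link, this tangent cone is unique. Consider a blow-up with $z_j\in C\cap S^8$. If $|z_j-z|/r_j$ is bounded, it is a translate of $C_0\times\R z$. Otherwise $z_j$ converges, at the scale $|z_j-z|$, to a regular point of $C_0\times\R z$, and the blow-up is flat.

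Suppose first that $C_0$ is quadratic. Then $\gamma_1=2$ and $\gamma_2=3$, and $C_0$ is strictly minimizing, cf.\ \cite{La,Cu}. So Proposition \ref{strict} applies.

Otherwise $\gamma_2<3$, by \eqref{seven}. By Section \ref{cyl} and Lemma \ref{lim}, each limit of $H$ at $z$ is smooth or congruent to $C_0\times\R$. In view of Proposition \ref{self}, it remains to prove the following.

\begin{lemma} If $m=7$ and $\gamma_2<3$, every positive Jacobi field $u$ on $\reg(C_0\times\R)$ is square integrable on bounded sets.\end{lemma}

\pf Let $\varphi>0$ be the first eigenfunction on the link of $C_0$, and put $\bar u(r,y)=\int u(r\xi,y)\varphi(\xi)\,d\xi$. Then
\[\bar u_{rr}+6r^{-1}\bar u_r+\gamma_1\gamma_2r^{-2}\bar u+\bar u_{yy}=0.\]
The Harnack inequality and interior estimates give $u\approx\bar u$ and $r|\nabla\bar u|+r^2|\nabla^2\bar u|\lesssim\bar u$. So $\log\bar u$ is Lipschitz for the hyperbolic metric on the half-plane, and $\bar u$ grows at most polynomially in $y$. Thus $I(r)=\int\bar u(r,y)(\cosh y)^{-1}dy$ is finite. Integration by parts gives
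\[\big|I''+6r^{-1}I'+\gamma_1\gamma_2r^{-2}I\big|\le I.\]
In the variable $-\log r$ this is a constant coefficient equation with exponents $\gamma_1,\gamma_2$ and an exponentially small perturbation. Fix $\gamma\in(\gamma_2,3)$. Gronwall's lemma gives $I\lesssim r^{-\gamma}$ as $r\to0$. On bounded sets the Harnack inequality gives $\bar u\lesssim I(r)/r$. Hence, for each fixed $R$,
\[\int_{B_R}u^2\lesssim\int_0^Rr^5I(r)^2\,dr\lesssim\int_0^Rr^{5-2\gamma}\,dr<\infty.\]
\qed

So each leaf of $C$ is tame, and Proposition \ref{liou} gives case (A). This completes the proof of the Theorem.

\begin{thebibliography}{CMS}\small
\bibitem[BG]{BG} E.~Bombieri, E.~Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, Invent. Math. 15 (1972).
\bibitem[CMS]{CMS} O.~Chodosh, C.~Mantoulidis, F.~Schulze, Generic regularity for minimizing hypersurfaces in dimensions 9 and 10, Publ. Math. IH\'ES, doi:10.5802/pmihes.25.
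\bibitem[Cu]{Cu} H.~Cui, Laplacian algebras and subcalibrations for minimal hypercones, arXiv:2609.17217.
\bibitem[ES]{ES} N.~Edelen, G.~Sz\'ekelyhidi, A Liouville-type theorem for cylindrical cones, arXiv:2301.05967.
\bibitem[HS]{HS} R.~Hardt, L.~Simon, Area minimizing hypersurfaces with isolated singularities, J. Reine Angew. Math. 362 (1985).
\bibitem[I]{I} T.~Ilmanen, A strong maximum principle for singular minimal hypersurfaces, Calc. Var. PDE 4 (1996).
\bibitem[La]{La} G.~Lawlor, A sufficient criterion for a cone to be area-minimizing, Mem. Amer. Math. Soc. 446 (1991).
\bibitem[Lo]{Lo} J.~Lohkamp, Minimal smoothings of area minimizing cones, arXiv preprint, October 2018.
\bibitem[MS]{MS} J.~Michael, L.~Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. 26 (1973).
\bibitem[N]{N} G.~Niu, A quantitative inequality for general area-minimizing hypercones, arXiv:2609.24958.
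\bibitem[P]{P} O.~Perdomo, First stability eigenvalue characterization of Clifford hypersurfaces, Proc. Amer. Math. Soc. 130 (2002).
\bibitem[S1]{S1} L.~Simon, Lectures on Geometric Measure Theory, ANU, 1983.
\bibitem[S2]{S2} L.~Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).
\bibitem[S3]{S3} L.~Simon, A strict maximum principle for area minimizing hypersurfaces, J. Differential Geom. 26 (1987).
\bibitem[S4]{S4} L.~Simon, A Liouville-type theorem for stable minimal hypersurfaces, arXiv:2101.06404.
\bibitem[Ss]{Ss} J.~Simons, Minimal varieties in Riemannian manifolds, Ann. of Math. 88 (1968).
\bibitem[SW]{SW} B.~Solomon, B.~White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, Indiana Univ. Math. J. 38 (1989).
\bibitem[W]{W} Z.~Wang, Mean convex smoothing of mean convex cones, Geom. Funct. Anal. 34 (2024), arXiv:2202.07851.
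\bibitem[Wh]{Wh} B.~White, The maximum principle for minimal varieties of arbitrary codimension, Comm. Anal. Geom. 18 (2010).
\end{thebibliography}

\end{document}
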